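\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{parskip}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Dc}{\mathcal D}
\DeclareMathOperator{\Tr}{Tr}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{question}[thm]{Question}

\title{Spectra of hyperbolic groups:\\ fast computation and transcendence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We study both endpoints of the spectrum of the simple random walk on a hyperbolic group.
\begin{itemize}
\item The upper endpoint, which is the spectral radius, can be computed to $n$ digits in time polynomial in $n$. This applies to surface groups, and in fact to every finitely generated subgroup of a hyperbolic group.
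\item The lower endpoint can be transcendental. Equivalently, the Laplacian of a hyperbolic Cayley graph can have transcendental spectral radius.
\end{itemize}
The first result comes from approximating the Word Problem by context-free languages, with a doubly exponentially small error on the growth rate.
\end{abstract}

Let $G$ be a group generated by a finite symmetric multiset $S$, and let $p(N)$ be the proportion of words in $S^N$ that represent the identity. The Markov operator $\frac1{|S|}\sum_{s\in S}s$ is self-adjoint on $\ell^2(G)$. The largest point of its spectrum is the \emph{spectral radius}
\[ \rho(G,S)=\lim_{N\to\infty}p(2N)^{1/2N}, \]
and we write $\rho_-(G,S)$ for the smallest point.

For virtually free groups these numbers are well understood. The Word Problem is context-free, the series $\sum p(N)z^N$ is algebraic, and so $\rho$ and $\rho_-$ are algebraic numbers \cite{MS,CS}. At the other extreme, Bodart and Osin \cite{BO}, answering a question of Kassabov and Pak \cite{KP}, found finitely presented groups whose spectral radius is transcendental because it is not even computable.

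Hyperbolic groups lie in between, and the test case is the surface group of genus $2$ with its standard generators. Whether its spectral radius is algebraic is a question of Sarnak \cite{GH}. Even its decimal expansion has been hard to reach: a series of papers \cite{BCCH,Nag,Bar,Gou15} arrived at $0.662772\le\rho\le0.662816$. The Rapid Decay property shows that the spectral radius of a hyperbolic group is computable, see \cite[\S5.1]{BO} and \cite{Gol}. To obtain $n$ digits, that argument counts closed paths whose \emph{length} is exponential in $n$.

We show that polynomial time is enough.

\begin{mainthm}\label{thm:A}
Let $G$ be a finitely generated subgroup of a hyperbolic group, and $S$ a finite symmetric generating multiset of $G$. There is an algorithm which computes $\rho(G,S)$ within $2^{-n}$ in time polynomial in $n$. There is also an algorithm which computes $p(N)$ exactly in time polynomial in $N$.
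\end{mainthm}

The algorithms, and the degrees of the polynomials, depend on $(G,S)$. Since $\|a\|^2=\|a^*a\|$, the theorem also covers the reduced norm of every element with non-negative rational coefficients in the group ring of a hyperbolic group.

Thus hyperbolic groups resemble free groups as far as complexity goes. Arithmetically they do not.

\begin{mainthm}\label{thm:B}
There exist a hyperbolic group $G$ and a finite symmetric generating set $S\subset G\setminus\{e\}$ such that $\rho_-(G,S)$ is transcendental. Equivalently, the Laplacian $\sum_{s\in S}(1-s)$ has transcendental spectral radius on $\ell^2(G)$.
\end{mainthm}

Theorem \ref{thm:B} concerns the lower endpoint only. We do not prove that $\rho(G,S)$ is transcendental for any hyperbolic group, and we do not answer Sarnak's question. The obstacle is described in \S\ref{ssec:top}.

By the Muller--Schupp theorem, a one-ended group never has context-free Word Problem. The main ingredient of Theorem \ref{thm:A} is that, in hyperbolic groups, very little is missing.

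\begin{mainthm}\label{thm:C}
Let $(G,S)$ be as in Theorem \ref{thm:A}. There exists $\alpha>0$ such that, for all large $L$, some deterministic pushdown automaton of size $2^{O(L)}$ accepts only words representing $e$, and accepts a language of growth rate $|S|\rho_L$, where $\rho_L$ is algebraic and
\[ 0\le\rho(G,S)-\rho_L\le\exp(-e^{\alpha L}). \]
\end{mainthm}

Several ideas are borrowed. Section \ref{sec:detours} is the barrier argument of Gou\"ezel--Lalley \cite{GL} and Gou\"ezel \cite[\S2]{Gou14}; we give a proof because $S$ need not generate the ambient group. Algebraic lower bounds on $\rho$ from tree-like families of loops go back to Bartholdi \cite{Bar}. Lohrey \cite{Loh} showed that a stack and logarithmic memory suffice for the Word Problem of a hyperbolic group. Convex optimization was applied to singularities of generating functions in \cite{BBD}.

\section{Detours}\label{sec:detours}

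In Sections \ref{sec:detours}--\ref{sec:A}, the group $G=\langle S\rangle$ lies in a hyperbolic group $\Gamma$. If $G$ is finite or virtually cyclic, then $\rho=1$ and the Word Problem is deterministic context-free, so Theorems \ref{thm:A} and \ref{thm:C} are immediate. We therefore assume that $G$ is non-elementary.

We measure lengths $|x|$ and distances $d(x,y)$ in $\Gamma$ with a finite symmetric generating set containing the elements of $S$. The Gromov product at $c$ is $(x|y)_c$, and $(x|y)=(x|y)_e$. Fix $\delta\ge1$ such that
\begin{equation}\label{eq:hyp}
(x|z)_c\ge\min\{(x|y)_c,(y|z)_c\}-\delta,
\end{equation}
and such that each geodesic from $x$ to $y$ has a vertex within $(x|y)_c+\delta$ of $c$. The letter $C$ stands for constants depending only on these data.

Put $\sigma=|S|\rho(G,S)$. The \emph{weight} of a word of length $N$ is $\sigma^{-N}$. Let $a_N(g)$ be the number of words in $S^N$ representing $g$. Since $\sum_s s$ has norm $\sigma$ on $\ell^2(\Gamma)$,
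\begin{equation}\label{eq:upper}
\|a_N\|_2\le\sigma^N.
\end{equation}
The group $\Gamma$ has the Rapid Decay property \cite{dlH}, which gives $\sigma^k\le P(k)\|a_k\|_2$ for some polynomial $P$. As $\|a_k\|_2^2=a_{2k}(e)$, there is a constant $C_0$ with
\begin{equation}\label{eq:lower}
a_N(e)\ge N^{-C_0}\sigma^N\qquad\text{for all even }N\ge2.
\end{equation}

\subsection{First passage}

Let $F_z(g)$ be the generating function, by length, of the words which represent $g$ and have no proper prefix representing $g$. Put $F=F_{1/\sigma}$.

\begin{lemma}\label{lem:sphere}
We have $\sum_{|g|=k}F(g)^2\le C$ for all $k\ge0$.
\end{lemma}

\begin{proof}
Let $\frac1{2\sigma}\le z<\frac1\sigma$. The function $\mathfrak g=\sum_Nz^Na_N$ lies in $\ell^2(\Gamma)$. Cutting a path at its first visit to $x$ gives $\mathfrak g(x)=F_z(x)\mathfrak g(e)$ and $F_z(x)\mathfrak g(y)\le\mathfrak g(xy)$. Hence $F_z(x)F_z(y)\le F_z(xy)$. The sequence $u_k=\sum_{|g|=k}F_z(g)^2$ is summable. Choose $k$ where it is largest.

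Taking high powers of three independent elements of infinite order, we find $K$ and $t_1,t_2,t_3\in G$ such that the six elements $t_i^{\pm1}$ have pairwise Gromov products at most $K$ and lengths greater than $2K+3\delta$. Let $|x|=|y|=k$. By \eqref{eq:hyp}, each of the conditions $(x^{-1}|t_i)>K+\delta$ and $(t_i^{-1}|y)>K+\delta$ holds for at most one $i$. Let $t=t_i$ satisfy neither. Then $(t|ty)>K+2\delta$, so $(x^{-1}|ty)\le K+2\delta$, and $|xty|$ differs from $2k$ by at most $C$.

It follows that $x$ is at bounded distance from a geodesic $[e,xty]$, so the map $(x,y)\mapsto xty$ has bounded fibers. Moreover $F_z(x)F_z(y)\le CF_z(xty)$. Therefore
\[ u_k^2\le C\sum_{|j-2k|\le C}u_j\le Cu_k. \]
The resulting bound on $\max_k u_k$ is independent of $z$. Let $z$ increase to $1/\sigma$.
\end{proof}

\subsection{Going around a ball}

\begin{defi}
A word in $S^*$ is an \emph{$L$-detour} if it labels a path in $\Gamma$ from some $y$ to some $y'$, where $|y|,|y'|\le4L$ and $(y|y')\le\delta$, and all vertices $x$ of the path satisfy $|x|\ge L-1$.
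\end{defi}

\begin{prop}\label{prop:detour}
There exists $\kappa>0$ such that the following holds for all large $L$. Every $L$-detour has length at least $e^{\kappa L}$, and for every $N$ the $L$-detours of length at most $N$ have total weight at most $(N+1)^2\exp(-e^{\kappa L})$.
\end{prop}

\begin{proof}
For small $\varepsilon>0$ there is a metric $\varrho$ on $\Gamma$ such that $\frac12e^{-\varepsilon(x|x')}\le\varrho(x,x')\le e^{-\varepsilon(x|x')}$ for $x\ne x'$, see \cite[\S5]{Vai}. Fix the endpoints $y,y'$ and put $f(x)=\varrho(y,x)$. Then $f(y)=0$ and $f(y')\ge c:=\frac12e^{-\varepsilon\delta}$. Along an edge at $x$, the function $f$ changes by at most $e^{-\varepsilon(|x|-1)}$.

Let $M=\lceil e^{2\kappa L}\rceil$ and $\theta=c/3M$. Choose independent uniform random numbers $t_j\in[(3j-2)\theta,(3j-1)\theta]$ for $1\le j\le M$, and define the barriers
\[ A_j=\bigl\{x\in\Gamma : |x|\ge L-1,\ |f(x)-t_j|\le e^{-\varepsilon(|x|-1)}\bigr\}. \]
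If $2\kappa<\varepsilon$ and $L$ is large, then $e^{-\varepsilon(L-2)}\le\theta/2$. The barriers are then disjoint, and every detour from $y$ to $y'$ visits $A_1,\ldots,A_M$ in this order. So it has length at least $M-1\ge e^{\kappa L}$.

Let $T_j$ be the matrix with entries $F(x^{-1}x')$, for $x\in A_j$ and $x'\in A_{j+1}$. Such a pair satisfies $\varrho(x,x')\ge\theta$, hence $(x|x')\le h:=\varepsilon^{-1}\log(1/\theta)$. A given $g$ can be written as $x^{-1}x'$ with $(x|x')\le h$ in at most $C(|g|+1)M^C$ ways, because $x^{-1}$ lies within $h+\delta$ of a geodesic $[e,g]$. Next, $x$ belongs to $A_j$ with probability at most $CMe^{-\varepsilon|x|}$. Finally, $|x|+|x'|\ge\frac12|g|+L-1$ when $|x|,|x'|\ge L-1$. With Lemma \ref{lem:sphere}, this bounds the expected Hilbert--Schmidt norms:
\[ \mathbb E\sum_{j<M}\|T_j\|_{\mathrm{HS}}^2\le CM^Ce^{-\varepsilon L}\sum_{g}(|g|+1)e^{-\varepsilon|g|/2}F(g)^2\le CM^Ce^{-\varepsilon L}. \]
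The constants do not depend on $\kappa$, $y$ or $y'$. If $\kappa$ is small and $L$ is large, the right-hand side is below $\frac14$. We fix the $t_j$ so that $\|T_j\|\le\frac12$ for all $j$.

Cut a detour at its first visit to $A_1$, then at its next visit to $A_2$, and so on. The detours from $y$ to $y'$ of length at most $N$ have total weight at most $\langle\phi,T_1\cdots T_{M-1}\psi\rangle$, where $\phi$ and $\psi$ record the weights of the first and last pieces. By \eqref{eq:upper}, both vectors have norm at most $N+1$. Summing over the $2^{O(L)}$ pairs $(y,y')$ gives the bound $2^{O(L)}(N+1)^22^{1-M}$, which is enough.
\end{proof}

\section{Proof of Theorem \ref{thm:C}}\label{sec:C}

\subsection{The automaton}

Let $L>2\delta$ be an integer. For each $k\in\Gamma$ of length $4L$, fix a factorization $k=k'k''$ with $|k'|=|k''|=2L$. The states of the automaton $\Ac_L$ are the elements of length less than $4L$, and its stack symbols are the elements of length $2L$. On reading $s$ in state $g$, it forms $k=gs$ and acts as follows.
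\begin{itemize}
\item If $|k|=4L$, it pushes $k'$ and moves to the state $k''$.
\item If $|k|<L$ and the stack is non-empty, it pops the top symbol $u$ and moves to the state $uk$.
\item Otherwise it moves to the state $k$.
\end{itemize}
It starts in state $e$ with empty stack, and accepts if it ends in the same configuration. The product of the stack symbols and the state always equals the value of the prefix read so far. Hence accepted words represent $e$. Using Dehn's algorithm in $\Gamma$, we can write down $\Ac_L$ in time $2^{O(L)}$.

\begin{lemma}\label{lem:accept}
If $w$ represents $e$ and no subword of $w$ is an $L$-detour, then $\Ac_L$ accepts $w$.
\end{lemma}

\begin{proof}
Let $x_t$ be the value of the prefix of length $t$. If the stack at time $t$ is $u_1,\ldots,u_r$, we call $c_i=u_1\cdots u_i$ for $0\le i\le r$ the \emph{checkpoints}. We prove by induction on $t$ that, whenever $r\ge1$,
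\begin{equation}\label{eq:inv}
(c_{i-1}|c_{i+1})_{c_i}\le\delta\quad(0<i<r),\qquad d(c_i,x_t)\ge L\quad(0\le i\le r).
\end{equation}
This is clear just after a push on the empty stack. Assume that it holds up to time $t$, with $r\ge1$ at time $t$, and put $x=x_{t+1}$.

Let $y=x_{t_0}$ be the position at the time when $u_r$ was pushed. Then $d(c_r,y)=2L$ and $(c_{r-1}|y)_{c_r}=0$. Between times $t_0$ and $t$, the point $c_r$ was a checkpoint, so the path stayed at distance at least $L$ from it. Also $L-1\le d(c_r,x)\le4L$. As the subword from $t_0$ to $t+1$ is not a detour, we have $(y|x)_{c_r}>\delta$. Now \eqref{eq:hyp} gives $(c_{r-1}|x)_{c_r}\le\delta$.

Suppose that $(c_i|x)_{c_{i+1}}\le2\delta$ for some $i<r$. Then
\[ d(c_i,x)\ge(c_{i+1}|x)_{c_i}\ge2L-2\delta>L>2\delta. \]
If $i>0$, then \eqref{eq:hyp} and \eqref{eq:inv} give $(c_{i-1}|x)_{c_i}\le2\delta$. By descending induction, $d(c_i,x)\ge L$ for all $i<r$. The same holds for $i=r$, unless $u_r$ is popped at this step. If a symbol is pushed, the new checkpoint $c_{r+1}$ is the midpoint of a geodesic $[c_r,x]$. So $d(c_{r+1},x)=2L$ and $(c_{r-1}|c_{r+1})_{c_r}\le(c_{r-1}|x)_{c_r}\le\delta$. This completes the induction.

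At the end of $w$ we have $x_t=e=c_0$. By \eqref{eq:inv} the stack is empty, so the state is $e$.
\end{proof}

\subsection{Counting accepted words}

Let $b_N$ be the number of words of length $N$ accepted by $\Ac_L$.

\begin{prop}\label{prop:count}
For all large $L$:
\begin{enumerate}
\item[(a)] $b_N=a_N(e)$ if $N<e^{\kappa L}$;
\item[(b)] $b_N\ge\frac12N^{-C_0}\sigma^N$ if $N\ge2$ is even and $N^{C_0+6}\le\exp(e^{\kappa L})$.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma \ref{lem:accept}, a rejected word representing $e$ has the form $uvu'$ with $v$ a detour. So (a) follows from Proposition \ref{prop:detour}. Given $v$ and the length of $u$, the word is determined by $u'u$, which represents the inverse of $v$. By \eqref{eq:upper}, the possible words $u'u$ have total weight at most $1$. Hence
\[ \sigma^{-N}\bigl(a_N(e)-b_N\bigr)\le(N+1)^3\exp(-e^{\kappa L}). \]
Under the hypothesis of (b), this is at most $\frac12N^{-C_0}$, and we conclude with \eqref{eq:lower}.
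\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
The accepted language is closed under concatenation, so its growth rate is $|S|\rho_L=\sup_N b_N^{1/N}\le\sigma$. It is deterministic context-free, so $\sum b_Nz^N$ is algebraic over $\Q(z)$ \cite{CS}, and $\rho_L$ is algebraic. The largest $N$ allowed in Proposition \ref{prop:count}(b) gives $\rho-\rho_L\le C(\log N)/N\le\exp(-e^{\kappa L/2})$ for large $L$.
\end{proof}

\section{Proof of Theorem \ref{thm:A}}\label{sec:A}

By Theorem \ref{thm:C}, an automaton of size polynomial in $n$ determines $n$ digits of $\rho$. However, the degree of $\rho_L$ could be exponential in the size of the automaton, so we cannot afford to compute its minimal polynomial. We use convexity instead.

\subsection{A quadratic system}

Let $|g|<4L$ and $|h|<L$. Let $X_g$ be the set of words leading from the state $g$ with empty stack to the accepting configuration. Let $Y_{g,h}$ be the set of words which, read from the state $g$ with non-empty stack, pop the initial top symbol at their last letter, with $k=h$ at that step. Words in $X_g$ represent $g^{-1}$, and words in $Y_{g,h}$ represent $g^{-1}h$. These languages are generated by the rule $X_e\to(\text{empty word})$ and, for $s\in S$ and $k=gs$, by the rules
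\[
\begin{array}{lll}
X_g\to sX_k, & Y_{g,k}\to s & \text{if }|k|<L,\\[1mm]
X_g\to sX_k, & Y_{g,h}\to sY_{k,h} & \text{if }L\le|k|<4L,\\[1mm]
X_g\to sY_{k'',f}X_{k'f},\quad & Y_{g,h}\to sY_{k'',f}Y_{k'f,h}\quad & \text{if }|k|=4L\text{ and }|f|<L.
\end{array}
\]
This grammar is unambiguous. Indeed, the first letter determines the rule up to the choice of $f$ and $h$. By induction on length, for each $g$ a word has at most one prefix derived from some $Y_{g,h}$, and $h$ and the derivation are unique. The claim for $X_g$ follows.

Let $m=2^{O(L)}$ be the number of variables. Replacing each letter by $z$ and adding up the rules, we get a system $y=\Phi_z(y)$ in $\R^m$, where $\Phi_z$ has degree at most $2$ and non-negative coefficients. The iterates $\Phi_z^j(0)$ increase to the vector of generating functions. Therefore
\begin{equation}\label{eq:super}
y\ge0\text{ and }\Phi_z(y)\le y\quad\Longrightarrow\quad\sum_Nb_Nz^N\le\max_iy_i.
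\end{equation}

The system also determines the coefficients up to degree $N$ recursively, in time polynomial in $m$ and $N$. By Proposition \ref{prop:count}(a), we have $p(N)=b_N/|S|^N$ for some $L=O(\log N)$. This proves the second assertion of Theorem \ref{thm:A}.

\subsection{A convex test}

Let $n$ be large. Put
\[ \eta=2^{-n},\qquad L=\lceil2\kappa^{-1}\log n\rceil,\qquad\beta=\frac{\eta}{2m},\qquad U=\lceil\log(1/\beta)\rceil, \]
so that $m=n^{O(1)}$. For $z>0$, define
\[ \Psi_z(u)=\max_i\bigl(\log\Phi_{z,i}(e^{u_1},\ldots,e^{u_m})-u_i\bigr),\qquad\mu(z)=\min_{u\in[-U,U]^m}\Psi_z(u), \]
where we omit the components $\Phi_{z,i}$ that vanish identically. The logarithm of a sum of exponentials of affine functions is convex. So $\Psi_z$ is convex, and it is $3$-Lipschitz for the supremum norm.

\begin{lemma}\label{lem:test}
If $\sigma z\ge1+\eta$, then $\mu(z)>0$. If $\sigma z\le1-\eta$, then $\mu(z)\le-\beta\eta/2$.
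\end{lemma}

\begin{proof}
Suppose that $\sigma z\ge1+\eta$. Since $e^{\kappa L}\ge n^2$, Proposition \ref{prop:count}(b) applies to $N=4^n$, and
\[ b_Nz^N\ge\tfrac12N^{-C_0}(1+\eta)^N\ge\tfrac12\,4^{-C_0n}\,2^{2^n}>e^U. \]
By \eqref{eq:super}, no $u\in[-U,U]^m$ satisfies $\Psi_z(u)\le0$.

Suppose now that $\sigma z\le1-\eta$. For each variable, add a new letter and a rule producing this letter. We let the letter represent the same element of $\Gamma$ as the variable does, namely $g^{-1}$ or $g^{-1}h$. The grammar remains unambiguous, and all words derived from a variable still represent its element. Count the old letters with coefficient $z$ and the new ones with coefficient $\beta$. The resulting sum of all letters is an operator on $\ell^2(\Gamma)$ of norm at most $\sigma z+m\beta\le1-\eta/2$. Hence the words representing any given element contribute at most $2/\eta$ in total.

The vector $\hat y$ of generating functions of the new grammar therefore satisfies
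\[ \hat y_i=\Phi_{z,i}(\hat y)+\beta,\qquad\beta\le\hat y_i\le2/\eta. \]
So $\log\hat y\in[-U,U]^m$, and $\Psi_z(\log\hat y)\le\log(1-\beta\eta/2)\le-\beta\eta/2$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:A}]
We use the ellipsoid method \cite[\S4.3]{GLS}. Given approximate evaluations of a convex function on $\R^m$, it finds the minimum over $[-U,U]^m$ within $\epsilon$ in time polynomial in $m$, $\log U$ and $\log(1/\epsilon)$. For rational $z$, the function $\Psi_z$ can be evaluated to any number of digits in polynomial time.

Given a dyadic $z\in(0,1]$ with $O(n)$ digits, we compute $\mu(z)$ within $\beta\eta/8$ and compare the result with $-\beta\eta/4$. By Lemma \ref{lem:test}, one outcome certifies $\sigma z<1+\eta$ and the other certifies $\sigma z>1-\eta$. As $1\le\sigma\le|S|$, a bisection with $n$ steps locates $1/\sigma$, and hence $\rho$, within $C2^{-n}$.
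\end{proof}

\section{Traces of inverse matrices}\label{sec:traces}

We turn to Theorem \ref{thm:B}, whose proof is independent of the previous sections. For a group $H$, let $\tau$ be the canonical trace on $C^*_r(H)$. For a square matrix over $C^*_r(H)$, put $\Tr K=\sum_i\tau(K_{ii})$.

\begin{defi}
A matrix $K$ over $C^*_r(H)$ is \emph{admissible} if it is positive and invertible, and $K^{-1}$ has entries in $\Q H$.
\end{defi}

Direct sums of admissible matrices are admissible. This section proves the following statement.

\begin{prop}\label{prop:K}
There exist a hyperbolic group $H$ and an admissible matrix $K$ over $C^*_r(H)$, whose size $D$ is a power of $2$, such that $\Tr K$ is transcendental and
\[ D\cdot\Tr(K^2)=2(\Tr K)^2. \]
\end{prop}

\subsection{Geometric series}

For a matrix $B$ over $\Q H$, replace each entry by its $\ell^1$-norm, and let $\|B\|_1$ be the largest row or column sum. This norm is submultiplicative and dominates the operator norm. Let $\Dc(H)\subset C^*_r(H)$ be the set of elements $u(1-B)^{-1}v$, where $u$ is a row, $v$ is a column and $B$ is a square matrix, all over $\Q H$, with $\|B\|_1<\frac14$.

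The set $\Dc(H)$ contains $\Q H$ and is closed under adjoints. It is closed under sums, by taking direct sums. It is closed under products, because for small rational $\epsilon>0$,
\[ u(1-B)^{-1}v\cdot u'(1-B')^{-1}v'=\begin{pmatrix}u&0\end{pmatrix}\begin{pmatrix}1-B&-\epsilon vu'\\0&1-B'\end{pmatrix}^{-1}\begin{pmatrix}0\\v'/\epsilon\end{pmatrix}. \]

\begin{lemma}\label{lem:linear}
Let $\xi_1,\ldots,\xi_r\in\tau(\Dc(H))$. There are self-adjoint matrices $M_0,P_1,\ldots,P_r$ over $\Q H$ such that $\|1-M_0\|_1<1$, the matrix $K_0=M_0^{-1}$ has entries in $\Dc(H)$, and $\xi_i=\Tr(K_0P_i)$ for all $i$.
\end{lemma}

\begin{proof}
Using a direct sum, write $\xi_i=\tau(u_i(1-B)^{-1}v_i)$ with a single $B$. Put $M_0=(1-B)^*(1-B)$, so that $\|1-M_0\|_1\le\frac9{16}$. Then $(1-B)^{-1}=K_0(1-B)^*$, hence $\xi_i=\Tr(K_0(1-B)^*v_iu_i)$. As $\xi_i$ is real, we can take for $P_i$ the self-adjoint part of $(1-B)^*v_iu_i$.
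\end{proof}

\begin{lemma}\label{lem:squares}
If $P$ is a self-adjoint matrix over $\Q H$ and $c\ge\|P\|_1$ is rational, then $c+P=W^*W$ for some rectangular matrix $W$ over $\Q H$.
\end{lemma}

\begin{proof}
For each term $qg$ of the entry $P_{ij}$, consider the row $w=\mathbf e_i+\operatorname{sign}(q)\,g\,\mathbf e_j$. The sum of all the matrices $\frac{|q|}2w^*w$ is $P$ plus a rational diagonal matrix with entries at most $\|P\|_1$. So $c+P$ is a combination of matrices $w^*w$ with non-negative rational coefficients. Each coefficient is a sum of rational squares, and we stack the resulting rows.
\end{proof}

Let $K_0$ be as in Lemma \ref{lem:linear}, let $W$ be a matrix over $\Q H$, and let $\Lambda$ be a diagonal matrix with positive rational entries. Then
\begin{equation}\label{eq:KW}
K(W,\Lambda)=\begin{pmatrix}1&0\\W&1\end{pmatrix}\begin{pmatrix}K_0&0\\0&\Lambda\end{pmatrix}\begin{pmatrix}1&W^*\\0&1\end{pmatrix}
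\end{equation}
is admissible and has entries in $\Dc(H)$.

\subsection{A transcendental trace}

Using the words of Rips \cite{Rips}, define an endomorphism of the free group $F(a,b)$ by
\[ \phi(a)=ab\,ab^2\cdots ab^{100},\qquad\phi(b)=ab^{101}ab^{102}\cdots ab^{200}. \]
It is injective, since these words do not commute. Consider the HNN extension
\[ H_0=\langle a,b,t\mid tat^{-1}=\phi(a),\ tbt^{-1}=\phi(b)\rangle. \]
The relators have length more than $5000$ and the pieces have length at most $400$. So the presentation is $C'(1/6)$, and $H_0$ is hyperbolic.

\begin{lemma}\label{lem:K1}
There is an admissible matrix $K_1$ with entries in $\Dc(H_0)$ such that $\Tr K_1$ is transcendental.
\end{lemma}

\begin{proof}
Put $x=\frac1{10}$ and
\[ Y=(1-xt)^{-1}\,a\,(1-xt^{-1})^{-1}\bigl(1-x(a^{-1}+b^{-1})\bigr)^{-1}\in\Dc(H_0). \]
Then $Y$ is the sum of the terms $x^{i+j+|w|}\,t^iat^{-j}w^{-1}$, over $i,j\ge0$ and positive words $w$ in $a,b$. The group element is trivial exactly when $i=j$ and $w=\phi^i(a)$. Hence
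\[ \vartheta:=\tau(Y)=\sum_{i\ge0}10^{-e_i},\qquad e_i=2i+|\phi^i(a)|. \]
As $e_{i+1}\ge3e_i$, the partial sums give infinitely many fractions $p/q$ with $0<\vartheta-p/q<2q^{-3}$. By Roth's theorem \cite{Roth}, $\vartheta$ is transcendental.

By Lemmas \ref{lem:linear} and \ref{lem:squares}, we have $\vartheta=\Tr(K_0W^*W)-c\Tr K_0$ for suitable $K_0$, $W$ and $c\in\Q$. On the other hand, $\Tr K(W,1)$ differs from $\Tr K_0+\Tr(K_0W^*W)$ by an integer. So at least one of $K_0$ and $K(W,1)$ has transcendental trace.
\end{proof}

\subsection{Adjusting the second moment}

The next lemma lets us move $\Tr(K^2)$ freely, while changing $\Tr K$ only by a rational number.

\begin{lemma}\label{lem:K2}
Let $\xi_1,\ldots,\xi_r\in\tau(\Dc(H))$ and let $\ell\ge1$ be an integer. There is a constant $A$ with the following property. For all rationals $q_1,\ldots,q_r\in[-\ell,\ell]$, there is an admissible matrix $K_2$, of size and operator norm at most $A$, such that
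\[ \Tr K_2\in\Q\qquad\text{and}\qquad\Tr(K_2^2)\in\sum_iq_i\xi_i+\Q. \]
\end{lemma}

\begin{proof}
Take $M_0,K_0,P_i$ from Lemma \ref{lem:linear}, and let $d$ be their size. By Lemma \ref{lem:squares}, we can write $P_i=W_i^*W_i-Z_i^*Z_i$. Since $\|1-M_0\|_1<1$, the same lemma gives, for a large integer $c$, a matrix $W_0$ with
\[ cM_0=2+W_0^*W_0+\sum_{i=1}^r(W_i^*W_i+Z_i^*Z_i). \]
Let $W$ be obtained by stacking the blocks $1$, $W_0$, $W_i$ and $Z_i$. On the corresponding blocks, let $\Lambda$ be equal to $2\ell$, $\ell$, $\ell+\frac{q_i}2$ and $\ell-\frac{q_i}2$. Then
\[ 1+W^*W=cM_0,\qquad W^*\Lambda W=\ell cM_0+\frac12\sum_iq_iP_i. \]
Put $V=\binom1W$. The first identity shows that $\Pi=c^{-1}VK_0V^*$ is an orthogonal projection of trace $d$. The matrix \eqref{eq:KW} is $K_2=c\,\Pi+(0\oplus\Lambda)$. Its norm is at most $c+2\ell$, and its size does not depend on the $q_i$. Finally, $\Tr K_2=cd+\Tr\Lambda$ and
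\begin{align*}
\Tr(K_2^2)&=c^2d+2\Tr(K_0W^*\Lambda W)+\Tr(\Lambda^2)\\
&=c^2d+2\ell cd+\Tr(\Lambda^2)+\sum_iq_i\xi_i.\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:K}]
Let $H=H_0*H_0$. View $K_1$ as a matrix over the first factor, and put $\gamma=\Tr K_1$ and $\gamma_2=\Tr(K_1^2)$. Both lie in $\tau(\Dc(H_0))$. If $\gamma=\tau(Y)$ and $Y'$ is the copy of $Y$ in the second factor, then $\gamma^2=\tau(YY')$. So $\gamma,\gamma^2,\gamma_2\in\tau(\Dc(H))$.

Let $D$ be a large power of $2$. Lemma \ref{lem:K2} provides an admissible $K_2$, with size and norm bounded independently of $D$, such that
\[ \Tr K_2\in\Q,\qquad\Tr(K_2^2)\in4\gamma+\frac2D\gamma^2-\gamma_2+\Q. \]
The numbers
\[ T_1=D-\Tr K_2,\qquad T_2=\frac2D(D+\gamma)^2-\gamma_2-\Tr(K_2^2) \]
are then rational, with $T_1=D+O(1)$ and $T_2=2D+O(1)$. Let $D'$ be $D$ minus the size of $K_1\oplus K_2$. For large $D$ we have $T_1^2/D'<T_2<T_1^2$.

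By continuity, some positive real diagonal matrix of size $D'$ has trace $T_1$ and square of trace $T_2$. Approximate it by a rational diagonal matrix with trace $T_1$ and square of trace $T_2-2\epsilon$, where $\epsilon>0$ is small. Write $\epsilon$ as a sum of four rational squares, and place the four roots in four symmetric pairs of off-diagonal positions. We obtain a positive definite rational matrix $K_3$ with $\Tr K_3=T_1$ and $\Tr(K_3^2)=T_2$.

The matrix $K=K_1\oplus K_2\oplus K_3$ has size $D$, and satisfies $\Tr K=D+\gamma$ and $\Tr(K^2)=\frac2D(D+\gamma)^2$.
\end{proof}

\section{Proof of Theorem \ref{thm:B}}

\subsection{The edge of a free sum}

The relation in Proposition \ref{prop:K} says that a certain critical point lies exactly at $0$. The next lemma is the usual computation for free products, compare \cite[\S9]{Woe}.

\begin{lemma}\label{lem:edge}
Let $M,M'$ be free, identically distributed, positive invertible elements of a $C^*$-algebra with a faithful tracial state $\varphi$. If $\varphi(M^{-2})=2\varphi(M^{-1})^2$, then the smallest point of the spectrum of $M+M'$ is $1/\varphi(M^{-1})$.
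\end{lemma}

\begin{proof}
For $w\le0$, put $m_j(w)=\varphi((M-w)^{-j})$ and $h(w)=2w+1/m_1(w)$. Let $R(z)=\varphi((M+M'-z)^{-1})$. Voiculescu's addition formula \cite{Voi} states that
\[ R(h(w))=m_1(w)\qquad\text{for $w$ near $-\infty$}. \]
We have $h'=2-m_2/m_1^2$, so $h'(0)=0$. The logarithmic derivative of $m_2/m_1^2$ is $2m_3/m_2-2m_2/m_1$. It is positive by the Cauchy--Schwarz inequality, as $M$ is not a scalar. Hence $h'>0$ on $(-\infty,0)$. So $m_1\circ h^{-1}$ is real analytic on $(-\infty,h(0))$, it agrees with $R$ near $-\infty$, and its derivative $m_2/h'$ tends to infinity at $h(0)$.

Let $\lambda$ be the smallest point of the spectrum. The function $R$ is analytic on $(-\infty,\lambda)$, so $\lambda\le h(0)$. If $\lambda<h(0)$, then $R$ extends analytically across $\lambda$, with real values on the real axis. By Stieltjes inversion, the distribution of $M+M'$ then has no mass near $\lambda$, which contradicts faithfulness. Hence $\lambda=h(0)$.
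\end{proof}

\subsection{From matrices to a group}

Take $H$, $K$ and $D=2^r$ from Proposition \ref{prop:K}. Let $Q\le GL_D(\Q)$ consist of the $r$-fold tensor products of matrices in the dihedral group generated by $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$. This group of orthogonal matrices has order $2D^2$ and spans $M_D(\Q)$. It contains the central element $\zeta=-I$, and all its elements outside $\langle\zeta\rangle$ have trace zero. Define
\[ G_1=(H\times Q)*_{\langle\zeta\rangle}(H\times Q). \]
It is hyperbolic, being an amalgam of hyperbolic groups over a finite subgroup.

The element $\pi=\frac12(1-\zeta)$ of $\Q G_1$ is a central projection, and $\varphi=2\tau$ is a faithful tracial state on $\pi C^*_r(G_1)$. For each of the two factors, there is a $*$-isomorphism $\pi\Q[H\times Q]\cong M_D(\Q H)$ carrying $\varphi$ to $\frac1D\Tr$. The centered elements of these algebras are spanned by the $\pi g$ with $g\notin\langle\zeta\rangle$. By the normal form theorem for amalgams, the two algebras are therefore free.

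Let $M,M'\in\pi\Q G_1$ be the two copies of $K^{-1}$. By Lemma \ref{lem:edge}, the spectrum of $M+M'$ on $\pi\ell^2(G_1)$ starts at $D/\Tr K$. Choose an integer $q>D/\Tr K$ and put $a=M+M'-q\pi$. The spectrum of $a$ on $\ell^2(G_1)$ starts at the negative transcendental number $D/\Tr K-q$.

\subsection{From signs to a generating set}

Let $T$ be a finite symmetric generating set of $G_1$ containing $e$ and the support of $a$. For a large integer $c$, the self-adjoint element
\[ b=a+c\,(1+\zeta)\Bigl(|T|+\sum_{g\in T}g\Bigr) \]
has non-negative coefficients, which are positive on $T$. The second term is a positive operator vanishing on $\pi\ell^2(G_1)$, while $a$ vanishes on the orthogonal complement. So the spectra of $a$ and $b$ start at the same point. After clearing denominators, $b=\sum n_gg$ has non-negative integer coefficients, and its spectrum starts at a transcendental number $\lambda<0$.

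It remains to remove the multiplicities. Let $E=(\Z/2)^k$ with $k$ large, and $j=\lfloor(|E|-1)/\max n_g\rfloor$. Choose subsets $A_g=A_{g^{-1}}$ of $E\setminus\{0\}$ with $|A_g|=jn_g$, such that
\[ \Bigl|\sum_{x\in A_g}\chi(x)\Bigr|=O\bigl(\sqrt{k|E|}\bigr)\qquad\text{for all non-trivial characters $\chi$ of $E$.} \]
Uniformly random subsets have this property with high probability, by Hoeffding's inequality. Put
\[ G=G_1\times E,\qquad S=\{(g,x) : x\in A_g\}. \]
The group $G$ is hyperbolic, and $S$ is finite, symmetric and avoids the identity. No non-trivial character is constant on $A_e$, so $A_e$ generates $E$ and $S$ generates $G$.

Decompose the operator $\sum_{s\in S}s$ along the characters of $E$. The trivial character gives $jb$, and the others give operators of norm $o(j)$. For large $k$, we conclude that $\rho_-(G,S)=j\lambda/|S|$, which is transcendental. \qed

\section{Further remarks}

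\subsection{The upper endpoint}\label{ssec:top}

The proof of Theorem \ref{thm:B} controls the Markov operator on the subspace where $\zeta$ acts by $-1$, and it relies on cancellations there. The spectral radius is unchanged by a quotient with finite kernel. So it is attained on the subspace where $\zeta$ acts trivially, and there we have no exact formula.

\begin{question}
Is $\rho(G,S)$ transcendental for some hyperbolic group $G$ and some finite symmetric generating set $S$?
\end{question}

\subsection{Testing for algebraicity}

The algorithm of Kannan, Lenstra and Lov\'asz \cite{KLL} recovers an algebraic number of degree at most $d$ and height at most $h$ from a number of digits polynomial in $d$ and $\log h$. Combined with Theorem \ref{thm:A}, it gives a test running in time polynomial in $d$ and $\log h$. The test either proves that the spectral radius of the surface group is not such a number, or returns the only possible minimal polynomial. We have not implemented the algorithm of Theorem \ref{thm:A} or optimized its exponent.

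\subsection{Signed coefficients}

Positivity is used in Lemma \ref{lem:sphere}, in Proposition \ref{prop:count} and in the convex test. Thus our method does not make Goldbring's theorem \cite{Gol} efficient on the whole group ring.

\begin{question}
Let $\Gamma$ be hyperbolic and $a\in\Q\Gamma$. Can the reduced norm of $a$ be computed to $n$ digits in time polynomial in $n$?
\end{question}

\end{document}
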